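\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}
\newcommand{\A}{{\mathbb A}}\newcommand{\F}{{\mathbb F}}\newcommand{\Z}{{\mathbb Z}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\GL}{{\rm GL}}\newcommand{\Ad}{{\rm Ad}}\newcommand{\val}{{\rm val}}
\newcommand{\exc}{{\rm exc}}\newcommand{\wid}{{\rm wd}}
\newcommand{\se}{{\mathsf e}}\newcommand{\sh}{{\mathsf h}}\newcommand{\sff}{{\mathsf f}}
\newcommand{\bl}{{\boldsymbol\lambda}}\newcommand{\bz}{{\mathbf z}}
\newcommand{\cA}{{\mathcal A}}\newcommand{\cN}{{\mathcal N}}
\newcommand{\ov}{\overline}
\newcommand{\pf}{\noindent{\sc Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}{\bf From $p$-adic Galois representations of function fields\\ to supersingular Hecke modules}\end{center}
\begin{center}
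Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $K$ be a global function field of odd characteristic $p$ and let $F$ be one of its completions. Let $\Pi$ be the cuspidal automorphic representation of $\GL_2$ attached to an irreducible $p$-adic representation of ${\rm Gal}_K$ with finite inertia. We prove that every irreducible $\GL_2(F)$-subquotient of the reduction of $\Pi$ modulo $p$ is admissible and supersingular, and that its pro-$p$-Iwahori invariants form a simple Hecke module. As $\Pi$ varies, taking invariants is a bijection from these subquotients onto the simple supersingular Hecke modules. The subquotients are described explicitly, in terms of the integrable modules of level $p-1$ for affine ${\rm SL}_2$. We also show that in the unramified case the suitably normalized eigenform is $p$-adically integral and reduces to a non-abelian theta function of level $p-1$.
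\end{abstract}

\tableofcontents

\section{Introduction}

A supersingular irreducible representation of $\GL_2(\Q_p)$ over $k=\ov\F_p$ is determined by its invariants under a pro-$p$-Iwahori subgroup $I_0$, and these form a simple module over the Hecke algebra \cite{bre}, \cite{vig}. This rigidity underlies the correspondence with Galois representations \cite{col} and its realization in the cohomology of modular curves \cite{eme}. Grosse-Kl\"onne \cite{gk}, \cite{gk2} showed that the passage from supersingular Hecke modules to Galois representations survives, as a functor, for $\GL_n$ over any $p$-adic field.

The passage from representations of the group to Hecke modules is much less stable. For local fields $F\ne\Q_p$, taking $I_0$-invariants is in general not an equivalence \cite{oll}, \cite{koz}, and $\GL_2(F)$ has too many supersingular representations \cite{bp}. In characteristic $p$ they are never finitely presented \cite{hu}. If $p>3$ and the residue field is not $\F_p$, they come in infinite families \cite{she}, and some irreducible representations are not admissible \cite{gls}. One is led to ask which of them occur in the reductions of automorphic forms attached to Galois representations, and whether Hecke modules tell these apart. To our knowledge this has not been answered for any $F\ne\Q_p$; see \cite{loc} for the state of the problem over unramified $p$-adic fields. Here we answer it for all local fields of odd characteristic.

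Let $F=\F((t))$ with $\F$ finite of characteristic $p>2$. For each embedding $\F\to k$ choose an integrable highest weight module of level $p-1$ for the central extension of ${\rm SL}_2(k((t)))$. The tensor product of these modules is a representation of ${\rm SL}_2(F)$. Extending it to the subgroup of $\GL_2(F)$ where the determinant has even valuation, and inducing, one obtains for each simple supersingular Hecke module $M$ an irreducible admissible representation $\pi(M)$ of $\GL_2(F)$ with $\pi(M)^{I_0}\cong M$.

Now let $F$ be a completion of a global function field $K$, with adele ring $\A$. Let $\varrho:{\rm Gal}_K\to\GL_2(\ov\Q_p)$ be continuous, irreducible and almost everywhere unramified, with finite image on each inertia group. By theorems of Tsuzuki \cite{tsu} and Abe \cite{abe}, there is a cuspidal automorphic representation $\Pi$ of $\GL_2(\A)$ over $\ov\Q_p$ whose Satake parameters, in the unitary normalization, are the Frobenius eigenvalues of $\varrho$. These are $p$-adic units, and we call a cuspidal representation with this property {\it unit-root}. Let $\ov\Pi$ be the space of reductions of the $\ov\Z_p$-valued automorphic forms in $\Pi$.

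\medskip\noindent{\bf Theorem \ref{main}:} {\it (a) If $\Pi$ is unit-root, every irreducible $\GL_2(F)$-subquotient of $\ov\Pi$ is isomorphic with $\pi(M)$ for a simple supersingular Hecke module $M$.

(b) Every $\pi(M)$ occurs in this way, for some $\varrho$ with finite image.

Thus $\pi\mapsto\pi^{I_0}$ is a bijection from the isomorphism classes of these subquotients onto the isomorphism classes of simple supersingular Hecke modules.}\medskip

No genericity is assumed, $\varrho$ may be residually reducible, and its ramification may be wild. The method also gives a global statement.

\medskip\noindent{\bf Theorem \ref{drin}:} {\it Let $K$ have genus $g$ and constant field $\F_{q_0}$. Let $\Pi$ be unit-root and everywhere unramified, and let $f\in\Pi$ be the spherical vector with first Fourier coefficient $q_0^{g-1}$. Then $f$ has values in $\ov\Z_p$, and on each coset of ${\rm SL}_2(\A)$ its reduction is a theta function of level $p-1$.}\medskip

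The idea is to measure a mod $p$ automorphic form by its degree as a polynomial on the orbits of the unipotent group. At a given level these orbits are finite $\F_p$-vector spaces. The unit-root condition bounds the denominators of the Fourier coefficients, and this forces the degree to grow at only half the maximal rate. We call such forms {\it tempered}.

Comparing the degrees along two opposite unipotent groups gives an integer, the {\it width} of a tempered form. A form of negative width vanishes on the diagonal torus. We then exhibit two families of operators which lower the width. The first is local, at auxiliary places. The second extracts the purely inseparable part of a differential on the curve which is attached to the form. Both commute with ${\rm SL}_2(F)$ and act nilpotently. A form which they kill comes from a conformal block of level $p-1$, and so it generates an integrable module at every place.

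Section \ref{local} contains the local representation theory. Section \ref{poly} gives a criterion for a function on adele classes to extend to a polynomial satisfying the vertex relations of level $p-1$. Theta functions are introduced in section \ref{theta}. Section \ref{temp}, the core of the paper, treats tempered forms, and section \ref{cusp} deduces the two theorems.

\medskip\noindent{\bf Remarks:} (a) We do not determine which $\pi(M)$ occur for a given $\varrho$, nor their multiplicities. In Theorem \ref{drin} we do not claim that the reduction is non-zero.

(b) Section \ref{local} is auxiliary and adapts classical methods: the bases of Feigin--Stoyanovsky \cite{fs}, Kempf's resolution, the restriction theorem of Curtis and Steinberg, and Jantzen's sum formula. Our use of a Laplacian for the latter is in the spirit of \cite{kk}. For earlier work on affine Weyl modules in characteristic $p$ see \cite{dkk}, \cite{lai}. The link between degrees and valuations of Fourier coefficients is the one familiar from the theorems of Stickelberger and Ax.

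\medskip\noindent{\it Notations:} The prime $p$ is odd, $\val(p)=1$, and $k$ is the residue field of $\ov\Z_p$. We fix $\sqrt p\in\ov\Q_p$. We put $G={\rm SL}_2$, and $\mathfrak g$ is its Lie algebra over $\F_p$, with standard basis $\se,\sh,\sff$. We write
$$\nu(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad\nu^-(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\quad\tau(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\quad w_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
For a place $y$ of $K$ let $F_y=\F_y((t_y))\supset{\mathcal O}_y$ be the completion, $d_y=[\F_y:\F_p]$, and $\Sigma_y$ the set of embeddings $\F_y\to k$. The elements $\sigma\in\Sigma_y$ are the {\it geometric points} over $y$. Each gives a map from $\ov K=K\otimes_{\F_p}k$ to $k((t_y))$. For $a\in\A^\times$ we put $\deg a=\sum_yd_y{\rm ord}_y(a)$.

\section{Mod $p$ representations of affine ${\rm SL}_2$}\label{local}

\subsection{Integrable modules of level $p-1$}

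Let $\widehat G$ be the Kac--Moody central extension of $G(k((t)))$ by $k^\times$. It is given by the tame symbol \cite{gar}. The two root subgroups and $G(k[[t]])$ lift canonically to $\widehat G$. Let $\widehat I$ be the standard Iwahori subgroup. Its pro-unipotent radical $N^+$ is generated by $\nu(k[[t]])$ and $\nu^-(tk[[t]])$. We use the usual notation $\alpha_0,\alpha_1,\delta,\rho,W$ for the affine root system, with $(\alpha_i,\alpha_i)=2$.

For a dominant weight $\lambda$, let $V_\Z(\lambda)$ be Garland's lattice in the irreducible module of highest weight $\lambda$, generated by a highest weight vector $v$. Put $V(\lambda)=V_\Z(\lambda)\otimes k$. We use the following facts \cite{mat}, \cite{fal}. The lattice $V_\Z(\lambda)$ is the union of its Demazure submodules, which are direct summands. Over $k$, these are dual to the sections of a line bundle ${\mathcal L}_\lambda$ on the Schubert varieties, or on their Demazure resolutions, and ${\mathcal L}_\lambda$ has no higher cohomology there.

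From now on $\lambda$ has level $(\lambda,\alpha_0)+(\lambda,\alpha_1)=p-1$. The {\it vacuum module} $V_0$ is the one with $(\lambda,\alpha_1)=0$.

\medskip\noindent{\bf Definition:} A representation of $\widehat G$ over $k$ is {\it integrable of level $p-1$} if $c\in k^\times$ acts by $c^{p-1}$ and if, for each of the two standard maximal parahoric subgroups, it is a union of finite dimensional algebraic representations.\medskip

An $\widehat I$-eigenvector in such a representation has a dominant weight $\lambda$. Its matrix coefficients are sections of ${\mathcal L}_\lambda$ on the Demazure resolutions, so it is the image of $v$ under a homomorphism from $V(\lambda)$.

Put $e_n=\se\otimes t^n$ and $e(z)=\sum_ne_nz^{-n-1}$. Let ${\bf U}$ be the divided power algebra over $k$ on the $e_n$ with $n<0$, and let ${\bf u}=k[e_n]/(e_n^p)$ be the subalgebra which these $e_n$ generate. Inside ${\bf U}$ we read $e_n=0$ for $n\ge0$. By the ideal generated by a series we mean the one generated by its coefficients.

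\begin{lem}\label{fs}
(a) We have $e(z)^{(m)}=0$ on $V(\lambda)$ for $m\ge p$.

(b) We have $V(\lambda)=\bigcup_n\tau(t)^n{\bf u}v$, and $v$ generates $V(\lambda)$ under the Lie algebra.

(c) For the vacuum module the natural maps
$${\bf u}/(e(z)^{p-1}e'(z))\longrightarrow{\bf U}/(e(z)^{(m)};\,m\ge p)\longrightarrow{\bf U}v$$
are bijective.
\end{lem}

\pf Call $\prod e_n^{(m_n)}$ admissible if $m_n+m_{n-1}<p$ for all $n$. In characteristic $0$, (a) holds and the admissible monomials give a basis of the span of the vacuum vector under the $e_n$ \cite{fs}, \cite{pri}. In particular (a) holds over $\Z$.

If $m=m_n+m_{n-1}\ge p$, then $e_n^{(m_n)}e_{n-1}^{(m_{n-1})}$ occurs with coefficient $1$ in a coefficient of $e(z)^{(m)}$. All other monomials there have larger $\sum n^2m_n$. So the admissible monomials span the middle term in (c), and likewise over $\Z$.

They also span the left term. Indeed, a non-admissible monomial of ${\bf u}$ is divisible by some $e_n^ie_{n-1}^{p-i}$ with $0<i<p$. This occurs in $e(z)^{(p)}$ at an exponent prime to $p$, and hence it occurs in the derivative.

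The span of $v$ under the integral divided powers of the $e_n$ is a union of $W$-translates of Demazure modules, hence saturated. So the admissible monomials stay independent modulo $p$, which proves (c).

For any $\lambda$ we have seen that ${\bf U}v={\bf u}v$, and each Demazure module lies in some $\tau(t)^n{\bf U}v$. As $(\lambda,\alpha_i)<p$, the Lie submodule generated by $v$ contains both simple reflections of $v$. It is therefore $W$-stable, and (b) follows.\epf

Let ${\bf D}$ be the negative part of Garland's $\Z$-form. It is generated by the divided powers of the Chevalley generators ${\mathsf y}_0,{\mathsf y}_1$, and it is the distribution algebra of the ind-group $N^-$ opposite to $N^+$.

\begin{lem}\label{tor}
If $\mu$ is dominant, then ${\rm Tor}_i^{{\bf D}\otimes k}(k,V(\lambda))_\mu=0$ unless $i=0$ and $\mu=\lambda$.
\end{lem}

\pf We may assume $\mu\le\lambda$. Stratify the affine flag variety by the $N^-$-orbits $Y^w$. An open neighbourhood of $Y^w$ is the product of $Y^w$ with the Schubert cell of dimension $\ell(w)$, compatibly with the Schubert varieties. On each Schubert variety the local cohomology of ${\mathcal L}_\lambda$ along $Y^w$ therefore sits in degree $\ell(w)$, and the Cousin complex resolves the global sections. Passing to the limit weight by weight gives Kempf's resolution of the graded dual of $V(\lambda)$ (cf. \cite{kum}, Chapter IX).

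Let $\Phi_w$ be the set of positive roots which $w^{-1}$ makes negative. Filtered by pole order, the term indexed by $w$ has as quotients the graded sections of equivariant vector bundles on $Y^w$. These are coinduced from the stabilizer of $w$ in $N^-$, whose roots are $-\Phi_w$. Their fibres have weights in $\rho-w(\lambda+\rho)+{\mathbb N}\Phi_w$.

If the Tor group is non-zero, duality and Shapiro's lemma thus give $\mu+\rho\in w(\lambda+\rho)-{\mathbb N}\Phi_w$ for some $w$. Hence
$$\lambda+\rho\le w^{-1}(\mu+\rho)\le\mu+\rho\le\lambda+\rho.$$
So $w=1$ and $\mu=\lambda$, and then $i=0$.\epf

\begin{pro}\label{ss}
(a) The contravariant form on $V(\lambda)$ is non-degenerate. Hence $V(\lambda)^{N^+}=kv$ and $V(\lambda)$ is irreducible.

(b) Every integrable representation of level $p-1$ is a direct sum of modules $V(\lambda)$.
\end{pro}

\pf (a) We work over $\Z_{(p)}$ and write $V$ for the lattice. Let $c_\eta$ be the valuation of the discriminant of $V_\eta$. Put
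$$\Xi=\prod_{\beta>0}(1-e^{-\beta}),\qquad\sum_\eta A_\eta e^\eta=\Xi\cdot{\rm ch}\,V=\sum_w(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}.$$
Suppose that some $c_\mu$ is non-zero, and take $\mu$ maximal. By $W$-invariance $\mu$ is dominant, and $\mu<\lambda$. Put $\Delta=(|\lambda+\rho|^2-|\mu+\rho|^2)/2$, a positive integer.

{\it Step 1: We have}
\begin{gather}c_\mu=\sum_{\beta>0}\sum_{n\ge1}(\val\,\Delta-2\,\val\,n)A_{\mu+n\beta}.\label{sum}\end{gather}
Let $\mathfrak n$ be the span of the negative root vectors among the $\se\otimes t^n,\sh\otimes t^n,\sff\otimes t^n$. Its standard positive definite form is unimodular, as $p$ is odd. On the homology complex $C_i=(\Lambda^i{\mathfrak n}\otimes V)_\mu$ the Laplacian is the scalar $\Delta$ (\cite{kum}, section 3.4). So the differential multiplies the form by $\Delta$ on the orthogonal complement of its kernel. Comparing discriminants gives
$$\sum_i(-1)^i\val\,{\rm disc}\,C_i=-\val(\Delta)\sum_i(-1)^ii\,{\rm rk}\,C_i-2\sum_i(-1)^i{\rm length}\,H_i(C).$$
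By maximality the left hand side is $c_\mu$. The first term on the right is $\val(\Delta)\sum_{\beta,n}A_{\mu+n\beta}$.

For the last term let $U\subset{\bf D}$ be the enveloping algebra of $\mathfrak n$. Let $L$ be a graded ${\bf D}$-lattice with weights bounded above and weight spaces of finite rank. Let $\chi(L)$ be the weightwise alternating length of the homology of the fibre of
$$\Z_{(p)}\otimes^{\bf L}_UL\longrightarrow\Z_{(p)}\otimes^{\bf L}_{\bf D}L.$$
It is additive in $L$, hence equal to a fixed series times ${\rm ch}\,L$. For $L={\bf D}$ it is $\Xi$ times the generating series of the lengths of ${\bf D}/U$.

By Garland's basis theorem \cite{gar}, the index of $U$ in ${\bf D}$ in a given weight is the product of the numbers $\prod_\beta n_\beta!$, over the exponents $(n_\beta)$ of the PBW monomials of that weight. (For the imaginary roots this is the index of the power sums in the ring of symmetric functions.) It follows that
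$$\chi(L)=\Xi\cdot{\rm ch}\,L\cdot\sum_{\beta,n}\val(n)e^{-n\beta}.$$
By Lemma \ref{tor}, the alternating length of $H_*(C)$ is the coefficient of $e^\mu$ in $\chi(V)$. This proves (\ref{sum}).

{\it Step 2: The sum (\ref{sum}) is zero.} Put $\kappa=p+1$. A non-zero term has $|\mu+\rho+n\beta|^2=|\lambda+\rho|^2$. For $\beta=m\delta$ this says $\Delta=nm\kappa$. The term is then $(\val\,m-\val\,n)A_{\mu+nm\delta}$, and these terms cancel under $n\leftrightarrow m$.

Put $a=(\lambda+\rho,\alpha_1)$ and $b=(\mu+\rho,\alpha_1)$. For $\beta=\epsilon\alpha_1+m\delta$ with $\epsilon=\pm1$, the condition says $\Delta=nj$ with $j=n+\epsilon b+m\kappa$, and $\beta>0$ means $j>n$. In that case $A_{\mu+n\beta}=\theta(b+2\epsilon n)$, where $\theta$ is $\pm1$ on $\pm a+2\kappa\Z$ and $0$ elsewhere. Put
$$\psi(n,j)=\sum_{\epsilon\,:\,j-n\equiv\epsilon b\ (\kappa)}\theta(b+2\epsilon n).$$
This depends only on $n,j$ modulo $\kappa$, and it satisfies $\psi(j,n)=-\psi(n,j)$ and $\psi(-n,-j)=\psi(n,j)$.

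The real roots thus contribute $\sum_{nj=\Delta}\val(j)\psi(n,j)$. Write $\Delta=p^r\Delta_0$ with $p\nmid\Delta_0$. Since $p\equiv-1$ modulo $\kappa$, this contribution equals
$$\frac{r(r+1)}2\sum_{nj=\Delta_0}\psi((-1)^rn,j).$$
Here the summand changes sign under $n\leftrightarrow j$. So $c_\mu=0$, a contradiction.

(b) By (a) and Lemma \ref{tor}, no dominant weight occurs in $H^1(N^+,V(\lambda))$. Let $L$ be integrable, and let $L'$ be the sum of its submodules of type $V(\lambda)$. Then an $\widehat I$-eigenvector of $L/L'$ lifts to an $\widehat I$-eigenvector of $L$, which lies in $L'$. Hence $L=L'$.\epf

\subsection{The representations $\pi(M)$}

Let $F=\F((t))$ with $|\F|=q=p^d$. Let $\bl=(\lambda_\sigma)$ be a family of dominant weights of level $p-1$, taken modulo $\delta$ and indexed by the embeddings $\sigma:\F\to k$. Put $V(\bl)=\bigotimes_\sigma V(\lambda_\sigma)$. The product over $\sigma$ of the tame symbols of two elements of $F^\times$ lies in $\F_p^\times$, which acts trivially. So $V(\bl)$ is a smooth representation of $G(F)$.

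\begin{pro}\label{res}
The $G(F)$-representation $V(\bl)$ is irreducible and admissible, and its pro-$p$-Iwahori invariants are $kv$.
\end{pro}

\pf Write $V=V(\bl)$. Let $m\in V$ be fixed by $\nu(\F[[t]])$, and let $n$ be maximal such that $\nu((\F\otimes k)t^n)$ does not fix $m$. By Lemma \ref{fs}(a), the polynomial $a\mapsto\nu(at^n)m$ on $\F\otimes k=k^d$ has degree $<p$ in each variable. So it is non-constant on $\F$, and hence $n<0$. The same argument applies to $\nu^-$. Thus a pro-$p$-Iwahori invariant vector is fixed by each copy of $N^+$, and it lies in $kv$. It remains to show that $v$ generates $V$.

Fix one embedding. Then $V$ is the restriction of the tensor product of the $i$-th Frobenius twists of the $V(\lambda_\sigma)$, $0\le i<d$. This is a $\widehat G$-module of level $q-1$. The Lie algebra acts only on the first factor, so Lemma \ref{fs}(b) and induction on $d$ give $V=({\bf D}\otimes k)v$.

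Let $L_0$ be the $G(F)$-span of $v$, and let $L$ be the preimage of $(V/L_0)^{G(F)}$. As $G(F)$ is perfect, $V/L$ has no invariants. We show $V_\eta\subset L$ by descending induction on $|\eta|^2$. We may assume that $\eta$ is dominant and not the highest weight. Then $V_\eta$ is spanned by vectors $m={\mathsf y}_i^{(n)}m'$ with $n\ge1$ and $m'\in V_{\eta+n\alpha_i}\subset L$. Applying the root subgroup over $\F$ to $m'$ gives
$$\sum_{j\ge1,\ j\equiv n\ (q-1)}{\mathsf y}_i^{(j)}m'\in L.$$
The terms have weights $\eta+r(q-1)\alpha_i$. For $r\ne0$ these have larger norm than $\eta$, except when $r=-1$ and $(\eta,\alpha_i)=q-1$. Outside this case we get $m\in L$.

In the exceptional case $(\eta,\alpha_{1-i})=0$. By induction, the image of $V_\eta$ in $V/L$ is then fixed by the maximal compact subgroup $P$ attached to $\alpha_{1-i}$. The image of $m$ also lies in the image of $V_{s_i\eta}$, so it is fixed by $s_iPs_i^{-1}$. These two groups generate $G(F)$, and again $m\in L$.

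Thus $G(F)$ acts trivially on $V/L_0$. But any $m\in V$ is fixed by $\gamma=\tau(1+t^n)$ for large $n$, and then the Kac--Moody cocycle gives $(\gamma-1)(\sh\otimes t^{-n})m=\pm2nm$. Taking $p\nmid n$ shows that $V$ has no trivial quotient.\epf

Write the highest weight of level $q-1$ above as $(k_0,k_1)$, with $k_0+k_1=q-1$. Each such pair occurs exactly once. The Hecke operator of $s_i$ acts on $v$ by $-1$ if $k_i=q-1$, and by $0$ otherwise.

Let $\ov T$ be the diagonal torus of $\GL_2(\F)$. Then $G^+=F^\times\ov TG(F)$ has index $2$ in $\GL_2(F)$. Using the weight grading, extend $V(\bl)$ to $G^+$; the character of $F^\times\ov T$ on $v$ may be any extension of the given character of $\ov T\cap G(F)$. The induction to $\GL_2(F)$ has two-dimensional $I_0$-invariants. They are spanned by $v$ and its translate under $\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$, which exchanges $k_0$ and $k_1$.

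These invariants form a simple supersingular Hecke module $M$. Every such module arises, and it determines our choices up to this exchange (see \cite{vig}, or \cite{gk}, section 8.1). We denote the induced representation by $\pi(M)$. It is generated by its invariants, hence irreducible, admissible and supersingular.

By Clifford theory, an irreducible representation of $\GL_2(F)$ which has a central character and contains some $V(\bl)$ is one of the $\pi(M)$.

\section{Polynomial functions on adele classes}\label{poly}

A map between $\F_p$-vector spaces has {\it degree} $\le n$ if all its $(n+1)$-fold differences vanish. The zero map has degree $-\infty$.

Let $H$ be a finite $\F_p$-vector space and $H_k=H\otimes k$. The {\it truncation} of a polynomial on $H_k$ is its class modulo the $p$-th powers of the linear forms. A function $H\to k$ of degree $n$ is the restriction of a polynomial of degree $n$. A polynomial of degree $n$ restricts to a function of degree $n$ exactly if its top homogeneous part has non-zero truncation.

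We take $H=\A/(K+\Lambda)$, where $\Lambda=\prod_yt_y^{n_y}{\mathcal O}_y$ is a compact open subgroup. By the residue pairing, the dual of $H$ is the space $\Omega(\Lambda)\subset\Omega_K$ of differentials with poles of order $\le n_y$ at each $y$. Let $\bz\in H\otimes\Omega_K$ be the tautological element. At a geometric point $\sigma$ over $y$ it has the expansion $\sum_n[t_y^n]z^{-n-1}dz$, where $[t_y^n]\in H_k$ is the image of $t_y^n$ placed at $\sigma$.

We trivialize $\Omega_K$ by the differential of a separating variable, and we write $\bz'$ for the derivative of $\bz$. The symbol $\partial_\bz^{(m)}$ denotes the divided derivative in the direction $\bz$.

\medskip\noindent{\bf Definition:} A polynomial $P$ on $H_k$ is a {\it wheel polynomial} if $\partial_\bz^{(m)}P=0$ for all $m\ge p$.\medskip

For any place $y$ the map $E=(F_y/t_y^{n_y}{\mathcal O}_y)\otimes k\to H_k$ is onto. The wheel condition says that, on $E$, the polynomial $P$ is killed by the coefficients of $e(z)^{(m)}$, $m\ge p$, at each $\sigma\in\Sigma_y$.

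\begin{lem}\label{lift}
Truncation is a bijection from the homogeneous wheel polynomials of degree $n$ onto the homogeneous truncated polynomials of degree $n$ killed by $\partial_\bz^{p-1}\partial_{\bz'}$. In particular, a wheel polynomial has the same degree as its restriction to $H$ and is determined by it.
\end{lem}

\pf On $E$ the corresponding statement is dual to the first isomorphism in Lemma \ref{fs}(c). Let $\mathfrak b$ be the kernel of $E\to H_k$. It remains to see that a homogeneous wheel polynomial $P$ on $E$ which is killed by all $\partial_b$, $b\in\mathfrak b$, is invariant under $\mathfrak b$.

By induction on $n$, all proper divided derivatives of $P$ are invariant. Then $P(u+b)-P(u)$ is independent of $u$, hence additive in $b$. If it is non-zero, then $n\ge p$ is a power of $p$, and $P=P_0+l^n$. Here $P_0$ is a homogeneous polynomial on $H_k$, and $l$ is a linear form on $E$ which is non-zero on $\mathfrak b$.

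The wheel condition gives $P_0(\bz)=-l(\bz)^n$ at each $\sigma\in\Sigma_y$. A rational function on a curve which is an $n$-th power in a completion is an $n$-th power, since $n$ is a power of $p$. So $P_0(\bz)=-\omega^n$ for some $\omega\in\Omega(\Lambda)\otimes k$, and $l$ is the residue pairing with $\omega$. But this vanishes on $\mathfrak b$, a contradiction.\epf

Let $\sigma\in\Sigma_y$ and $q=|\F_y|$. In the group ring $k[F_y]$ put
$$D_{n,\sigma}^{(j)}=-\sum_{a\in\F_y}\sigma(a)^{q-1-j}[at_y^n]\quad(1\le j\le q-1),\qquad D_{n,\sigma}^{(0)}=1.$$
If $j=\sum j_ip^i$ is the expansion in base $p$, we have the standard identities (cf. \cite{ray})
\begin{gather}[at_y^n]=\sum_{j=0}^{q-1}\sigma(a)^jD^{(j)}_{n,\sigma},\qquad D_{n,\sigma}^{(j)}=\prod_i\frac{(D^{(1)}_{n,\sigma^{p^i}})^{j_i}}{j_i!},\qquad(D^{(1)}_{n,\sigma})^p=0.\label{ray}\end{gather}
So $D_{n,\sigma}^{(j)}$ lies in the $|j|$-th power of the augmentation ideal, where $|j|=\sum j_i$.

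An element of $\Omega_K\otimes_KK^{\rm perf}\otimes_{\F_p}k$ will be called a {\it perfect differential}. It has a value, relative to $dt_y$, at almost every geometric point, and it is determined by almost all of these values. Put
$${\mathcal Q}=\Omega_K\otimes_K(K^{\rm perf}/K)\otimes_{\F_p}k.$$

\begin{lem}\label{cur}
Let $\phi:H\to k$ and $u\in H$. For almost all $\sigma$, the numbers $(D^{(1)}_{-1,\sigma}\phi)(u)$ are the values of a perfect differential. Let $J\phi(u)$ be its class in $\mathcal Q$.

(a) We have $\deg J\phi\le\deg\phi-p$.

(b) If $J\phi=0$, then $\phi$ is the restriction of a wheel polynomial.
\end{lem}

\pf Let $P$ be a polynomial of degree $n=\deg\phi$ restricting to $\phi$. Let $d=d_y$ be large. The class of $at_y^{-1}$ in $H$ is $\sum_{i=0}^{d-1}(\sigma(a)\bz(\sigma))^{1/p^i}$. By Taylor's formula, $(D^{(1)}_{-1,\sigma}\phi)(u)$ is the value at $\sigma$ of
\begin{gather}\sum_{(n_i)}\Big(\prod_i\partial^{(n_i)}_{\bz^{1/p^i}}P\Big)(u),\label{tay}\end{gather}
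summed over the $(n_i)$ with $\sum n_i\le n$ and $\sum n_ip^{d-i}=1+j(q-1)$ for some $j$. Here $1\le j\le n+1$.

If $j\ge2$, the digit sum of $1+j(q-1)$ tends to infinity with $d$, whereas that of $\sum n_ip^{d-i}$ is at most $n$. So $j=1$, and the condition becomes $\sum n_i/p^i=1$. If $i\ge1$ is the last index with $n_i\ne0$, then $p\mid n_i$ and $\sum_ln_l\ge i(p-1)+1$. Thus (\ref{tay}) is independent of $d$, and it is a perfect differential.

The term $\partial_\bz P$ vanishes in $\mathcal Q$. The next term is $\partial^{(p)}_{\bz^{1/p}}P$, and all others have order $\ge2p-1$. This proves (a). It also shows that $J$ kills the restrictions of wheel polynomials.

Now let $J\phi=0$, and let $P_n$ be the top part of $P$. Then the truncation of $\partial^{(p)}_{\bz^{1/p}}P_n$ has coefficients in $K\otimes k$. So the truncation of $\partial_\bz^{(p)}P_n$ has coefficients in $K^p\otimes k$. Differentiating, we find that $\partial_\bz^{p-1}\partial_{\bz'}$ kills the truncation of $P_n$. By Lemma \ref{lift} we can lower the degree of $\phi$ by subtracting a wheel polynomial, and (b) follows by induction.\epf

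\section{Theta functions}\label{theta}

Let $\cA$ be the space of functions $G(K)\backslash G(\A)\to k$ which are fixed by an open subgroup. The group $G(\A)$ acts on it by right translation. We fix a place $x$. By reduction theory there is a compact set ${\mathcal C}\subset G(\A)$ with
\begin{gather}G(\A)=\bigcup_{r\ge0}G(K)\,\tau(t_x)^{-r}\,{\mathcal C}.\label{red}\end{gather}
Let $S_0\ni x$ be a finite set of places which contains those with $d_y=1$, and outside which $\mathcal C$ has components in $G({\mathcal O}_y)$.

An element of $k[G(F_y)/G({\mathcal O}_y)]$ can be applied to any $G({\mathcal O}_y)$-fixed vector. Put
$$T_y=1+\sum_{b\in\F_y}\nu(bt_y)\tau(t_y).$$
It kills the vacuum vector of $\bigotimes_{\sigma\in\Sigma_y}V_0$. Indeed, $T_y$ is the sum over an orbit of the stabilizer of an adjacent vertex of the tree. Under that group the vacuum vector generates the Steinberg representation of ${\rm SL}_2(\F_y)$, which has no invariants.

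Let $S\supset S_0$ be finite. Let ${\bf V}^S$ be the restricted tensor product of copies of $V_0$ over the geometric points outside $S$, with vacuum vector $v$. By Proposition \ref{res} it is spanned by $G(\A^S)v$. Let $\widehat G_S$ be the product of copies of $\widehat G$ over the geometric points above $S$, with their central subgroups $k^\times$ identified. Let $\Gamma\subset\widehat G_S$ be the preimage of $G(\ov K)$, a dense subgroup.

By Weil reciprocity, the product of the central extensions at all geometric points splits over $G(\ov K)$, compatibly with the root subgroups. Hence $\Gamma$ acts on the full linear dual of ${\bf V}^S$, with $c\in k^\times$ acting by $c^{p-1}$.

\medskip\noindent{\bf Definition:} $\Theta_S$ is the space of linear forms $\ell$ on ${\bf V}^S$ which are fixed by the intersection of $\Gamma$ with some congruence subgroup of $\widehat G_S$. By density, $\widehat G_S$ acts on $\Theta_S$, and hence so does $G(\A_S)$. The {\it theta functions of level $p-1$} are the elements of $\cA$ of the form
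$$f_\ell(g_Sg^S)=(g_S\ell)(g^Sv),\qquad\ell\in\Theta_S.$$

The map $\ell\mapsto f_\ell$ is injective and $G(\A_S)$-equivariant. In order that $\ell\in\Theta_S$, it suffices that for some $n\ge1$ it be fixed by $\nu(b)$ and $\nu^-(b)$ for all $b\in\ov K$ vanishing to order $n$ above $S$. Indeed, these elements generate a group containing the congruence subgroup of level $2n$, because
$$\nu(b)\nu^-(c)=\nu^-\Big(\frac c{1+bc}\Big)\tau(1+bc)\nu\Big(\frac b{1+bc}\Big).$$

\begin{pro}\label{thint}
With $\bl$ running over the families of dominant weights of level $p-1$ at the geometric points above $S$, we have
$$\Theta_S\cong\bigoplus_\bl V(\bl)\otimes{\rm Hom}_{G(\ov K)}(V(\bl)\otimes{\bf V}^S,k).$$
In particular, as a $G(F_x)$-representation, $\Theta_S$ is a direct sum of the representations in Proposition \ref{res}.
\end{pro}

\pf We first show that the invariants of a congruence subgroup in $\Theta_S$ are finite dimensional. The corresponding forms $f=f_\ell$ have a fixed level. For $y\notin S$ and $\omega\in\mathcal C$, the relation $T_yf=0$ gives
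$$(\omega f)(\tau(t_x)^{-r})=-\sum_{b\in\F_y}(\omega f)(\nu(bt_y)\tau(t_yt_x^{-r})).$$
If $r$ is large in terms of the level, the function $u\mapsto(\omega f)(\nu(u)\tau(t_yt_x^{-r}))$ is constant by Riemann--Roch, and the sum vanishes. By (\ref{red}), these forms are supported on a fixed finite set of double cosets.

For $b\in\ov K$ and $m\in{\bf V}^S$, the function $c\mapsto(\nu(cb)\ell)(m)$ on $k$ is a polynomial, and likewise for $\nu^-$. By density, the affine root subgroups of a parahoric subgroup therefore act algebraically on the invariants of any normal congruence subgroup. On the big cell, an element is a product of root elements and a central element with regular parameters. So the whole parahoric subgroup acts algebraically.

Thus $\Theta_S$ is integrable of level $p-1$ at each geometric point above $S$. We conclude with Proposition \ref{ss}, the multiplicity spaces being given by adjunction.\epf

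\noindent{\bf Remark:} The multiplicity spaces are the spaces of conformal blocks of level $p-1$ in characteristic $p$. This explains the terminology.

\section{Tempered automorphic forms}\label{temp}

\subsection{Excess and width}

\noindent{\bf Definition:} For $f\in\cA$ and $a\in\A^\times$, let $f_a$ be the function $u\mapsto f(\nu(u)\tau(a))$ on $\A/K$. The {\it excess} of $f$ is
$$\exc(f)=\sup_a\big(\deg f_a-(p-1)\deg a\big).$$
We call $f$ {\it tempered} if $\exc(gf)<\infty$ for all $g\in G(\A)$, and we write $\cA^t$ for the space of tempered forms. The {\it width} of $f\in\cA^t$ is $\wid(f)=\exc(f)+\exc(w_0f)$.\medskip

The excess of a sum is at most the maximum of the excesses. Moreover
\begin{gather}\exc((\nu(u)-1)f)\le\exc(f)-1,\qquad\exc(\tau(a)f)=\exc(f)+(p-1)\deg a.\label{exc}\end{gather}

\begin{lem}\label{neg}
If $\wid(f)<0$, then $f(\tau(a))=0$ for all $a\in\A^\times$.
\end{lem}

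\pf We have $f(\tau(a))=f(w_0\tau(a))=(w_0f)(\tau(a^{-1}))$. If this is non-zero, then $\exc(f)\ge-(p-1)\deg a$ and $\exc(w_0f)\ge(p-1)\deg a$.\epf

\subsection{Local relations}

Let $y\notin S_0$. We drop it from the notation, put $\tau=\tau(t)$, and let $k[F]$ act through $\nu$. For $\sigma\in\Sigma_y$ define elements of $k[G(F)/G({\mathcal O})]$ by
$$\se_\sigma=D^{(1)}_{-1,\sigma},\qquad\sff_\sigma=D^{(q-2)}_{1,\sigma}\tau,\qquad\sff_{\sigma,j}=D^{(j)}_{0,\sigma}\sff_\sigma,\qquad\sh_\sigma=\sff_{\sigma,1}.$$
Let $\cN_y$ be the span of the following elements, for all $\sigma$:
\begin{gather}T,\qquad w_0T,\qquad w_0T-D_{0,\sigma}^{(q-1)}T,\qquad D^{(j)}_{0,\sigma}T\quad(1\le j\le q-2),\label{gen1}\\
w_0\sff_{\sigma,q-1},\qquad\sff_{\sigma,j}\quad(3\le j\le q-1).\label{gen2}\end{gather}

\begin{lem}\label{rel}
(a) $\cN_y$ is stable under $G({\mathcal O})$.

(b) If $R$ is one of the elements (\ref{gen1}), (\ref{gen2}) and $f\in\cA^t$ is fixed by $G({\mathcal O})$, then $\wid(Rf)\le\wid(f)-1$.

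(c) We have $w_0\sff_\sigma=-\se_\sigma$ and $w_0\sh_\sigma=-\sh_\sigma$. For $b\in{\mathcal O}$, modulo $\cN_y$,
\begin{gather*}\nu(b)\se_\sigma\equiv\se_\sigma,\qquad\nu(b)\sh_\sigma\equiv\sh_\sigma-2\sigma(b)\se_\sigma,\\
\nu(b)\sff_\sigma\equiv\sff_\sigma+\sigma(b)\sh_\sigma-\sigma(b)^2\se_\sigma-\sigma(db/dt).\end{gather*}
\end{lem}

\pf For $b\in\F$ and $c\in\F^\times$ we have, modulo $G({\mathcal O})$ on the right,
$$w_0\nu(c+bt)\tau=\nu(-c^{-1}+c^{-2}bt)\tau,\qquad w_0\nu(ct)\tau=\nu(-c^{-1}t^{-1}),\qquad w_0\tau=\tau^{-1}.$$
Summation gives
\begin{align*}w_0T&=\tau^{-1}T,&w_0\nu(c)T&=\nu(-c^{-1})T,\\
w_0\sff_\sigma&=-\se_\sigma,&w_0\nu(c)\sff_\sigma&=\sigma(c)^2\nu(-c^{-1})\sff_\sigma.\end{align*}
So $w_0$ fixes $w_0T-D_{0,\sigma}^{(q-1)}T$, it sends $\sh_\sigma$ to $-\sh_\sigma$, and
\begin{gather*}w_0D^{(j)}_{0,\sigma}T=\pm D^{(q-1-j)}_{0,\sigma}T\quad(1\le j\le q-2),\\
w_0\sff_{\sigma,j}=\pm\sff_{\sigma,q+1-j}\quad(3\le j\le q-2),\qquad w_0\sff_{\sigma,q-1}=\sff_{\sigma,2}+\se_\sigma.\end{gather*}
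Next, $\nu({\mathcal O})$ fixes $\se_\sigma$ and $w_0T$, the group $\nu(t{\mathcal O})$ fixes $T$, and $\nu(t^2{\mathcal O})$ fixes $\sff_\sigma$. For $b\in\F$ we have $\nu(bt)\sff_\sigma=\sff_\sigma+\sigma(b)(T-1)$. The action of $\nu(\F)$ is given by (\ref{ray}). This proves (c), and also (a), since $w_0$ and $\nu({\mathcal O})$ generate $G({\mathcal O})$.

By (\ref{exc}), the elements $D_{0,\sigma}^{(j)}T$, $w_0T$, $\sff_{\sigma,j}$, $\se_\sigma$ change the excess by at most
$$-|j|,\qquad-d(p-1),\qquad1-|j|,\qquad-1$$
respectively. For (b) we add the bounds for $R$ and $w_0R$. For the elements (\ref{gen1}), and for $\sff_{\sigma,q-1}$ and $w_0\sff_{\sigma,q-1}$, the sum is at most $-d(p-1)$. For $\sff_{\sigma,j}$ with $3\le j\le q-2$ it is $2-|j|-|q+1-j|$. This is at most $-(p-1)$, because adding $j$ and $q+1-j$ involves a carry.\epf

\begin{lem}\label{nil1}
Let $f\in\cA^t$ be fixed by $G({\mathcal O}_y)$ for all $y$ outside $S\supset S_0$. For $n$ large in terms of $f$, we have $\cN_{y_1}\cdots\cN_{y_n}f=0$ for all distinct $y_1,\ldots,y_n\notin S$.
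\end{lem}

\pf Let $n$ exceed the finitely many numbers $\wid(\omega f)$, $\omega\in\mathcal C$. By Lemma \ref{rel}(a), an element $\omega\in\mathcal C$ maps $\cN_{y_1}\cdots\cN_{y_n}f$ to $\cN_{y_1}\cdots\cN_{y_n}\omega f$. By Lemma \ref{rel}(b), this space is spanned by forms of negative width. We conclude with Lemma \ref{neg} and (\ref{red}).\epf

\subsection{The inseparable part of the currents}

Let $\cA^t_0$ be the space of $f\in\cA^t$ which are killed by $\cN_y$ for almost all $y$. It is stable under $G(\A)$. For $g\in G(\A)$ let $g^y$ be $g$ with its component at $y$ replaced by $1$.

\begin{lem}\label{J}
Let $f\in\cA^t_0$, $g\in G(\A)$ and $X\in\{\se,\sh,\sff\}$. For almost all $\sigma$, the numbers $(X_\sigma f)(g^y)$ are the values of a perfect differential. Write ${\bf J}f(g)(X)$ for its class in $\mathcal Q$, and extend $\ov K$-linearly in $X$.

(a) ${\bf J}f(\gamma g)(X)={\bf J}f(g)(\Ad(\gamma)^{-1}X)$ for $\gamma\in G(K)$, and ${\bf J}(g'f)(g)={\bf J}f(gg')$ for $g'\in G(\A)$.

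(b) The map $u\mapsto{\bf J}f(\nu(u)\tau(a))(X)$ has degree at most $\exc(f)+(p-1)\deg a+c_X$, where $c_\se=-p$, $c_\sh=0$, $c_\sff=1$.

(c) ${\bf J}f$ has compact support modulo $G(K)$.
\end{lem}

\pf For $X=\se$, the existence of the differential and (b) follow from Lemma \ref{cur}, applied to $u\mapsto f(\nu(u)g)$.

For $\gamma\in G(K)$ we have $(X_\sigma f)((\gamma g)^y)=(\gamma_y^{-1}X_\sigma f)(g^y)$. Taking $\gamma=w_0$ and $\gamma=\nu(1)$, Lemma \ref{rel}(c) gives the existence for $\sff$ and $\sh$. It also gives the first formula in (a) for the generators $w_0$ and $\nu(b)$ of $G(K)$, because $db$ vanishes in $\mathcal Q$. The second formula is clear.

For $X=\sh,\sff$ we have $\exc(X_\sigma f)\le\exc(f)+c_X$ for almost all $\sigma$. An iterated difference of the map in (b) involves only finitely many adeles, so it can be tested at almost all $\sigma$. This proves (b).

By (b), ${\bf J}(\omega f)(\tau(t_x)^{-r})=0$ for $\omega\in\mathcal C$ and large $r$. This proves (c).\epf

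We now turn ${\bf J}$ into a family of operators on automorphic forms. Fix a place $\infty\ne x$. Let $\eta:{\mathcal Q}\to k((t))$ be $\ov K$-linear through one of the geometric points over $\infty$. Such maps separate the elements of $\mathcal Q$. For $X\in{\mathfrak g}\otimes k((t))$ put
$$(Q_{\eta,X}f)(g)=\mbox{constant term of }(\eta\circ{\bf J}f(g))(\Ad(g_\infty)X).$$
Here $\eta\circ{\bf J}f(g)$ is extended $k((t))$-linearly. We often suppress $\eta$.

By Lemma \ref{J}(a), the function $Q_Xf$ is left invariant under $G(K)$, and
\begin{gather}g\,Q_Xf=Q_{\Ad(g_\infty)X}\,gf\qquad(g\in G(\A)).\label{equi}\end{gather}
By Lemma \ref{J}(c), $Q_Xf=0$ for $X$ near $0$, so (\ref{equi}) shows that $Q_Xf\in\cA$.

The map $\Ad(\nu(u))$ sends $\se,\sh,\sff$ to $\se$, $\sh-2u\se$, $\sff+u\sh-u^2\se$. Degrees add under multiplication, and $u\mapsto u_\infty$ has degree $1$. So Lemma \ref{J}(b) gives
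$$\exc(Q_{cX}f)\le\exc(f)+c_X\qquad(X\in\{\se,\sh,\sff\},\ c\in k((t))).$$
Hence the $Q_X$ are endomorphisms of $\cA^t_0$ which commute with $G(F_x)$. Since $\Ad(w_0)$ exchanges the lines of $\se$ and $\sff$, we obtain
\begin{gather}\wid(Q_{c\se}f),\ \wid(Q_{c\sff}f)\le\wid(f)-(p-1),\qquad\wid(Q_{c\sh}f)\le\wid(f).\label{wq}\end{gather}

\begin{lem}\label{nil2}
Let $f\in\cA^t_0$. For $n$ large in terms of $f$, every product of $n$ operators $Q_{\eta_i,X_i}$ kills $f$.
\end{lem}

\pf Let $c\ge0$ bound the widths of the translates of $f$ under the compact set $\nu(\prod_y{\mathcal O}_y){\mathcal C}$, and let $n>2c$. By (\ref{red}) and (\ref{equi}), it suffices to show that $f'=Q_{X_1}\cdots Q_{X_n}\omega f$ vanishes at $b=\tau(t_x)^{-r}$, for $\omega\in\mathcal C$ and $r\ge0$.

Let $\mathfrak m$ be the $k((t))$-span of $\se$ and $\sff$, and let ${\mathfrak m}'=\Ad(\nu(-1)){\mathfrak m}$. Then ${\mathfrak m}+{\mathfrak m}'={\mathfrak g}\otimes k((t))$. By additivity we may assume that more than $c$ of the $X_i$ lie in $\mathfrak m$, or that more than $c$ of them lie in ${\mathfrak m}'$.

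In the first case, (\ref{wq}) shows that $f'$ is a sum of forms of negative width, so $f'(b)=0$. In the second case we write $f'(b)=f'(\nu(1)b)=(\nu(u)f')(b)$, where $u_x=t_x^{2r}$ and $u_y=1$ for $y\ne x$. By (\ref{equi}), the argument of the first case applies to $\nu(u)f'$.\epf

\subsection{The structure of tempered forms}

\begin{pro}\label{alg}
Let $f\in\cA^t_0$ with ${\bf J}f=0$. Then $f$ is a theta function of level $p-1$. If $f\ne0$, then $\wid(f)\ge0$.
\end{pro}

\pf Choose $S\supset S_0$ such that $f$ is fixed by $G({\mathcal O}_y)$ and killed by $T_y$ for all $y\notin S$. Let $a$ run over the finite products of powers of the $t_y$ with $y\notin S$. By Lemmas \ref{lift} and \ref{cur}(b), $f_a$ is the restriction of a unique wheel polynomial $P_a$.

Apply Lemma \ref{fs}(c), conjugated by $\tau(a)$, at all geometric points outside $S$. It yields a linear form $\ell_a$ on the span of the vectors $\nu(u)\tau(a)v\in{\bf V}^S$, $u\in\A^S\otimes k$, with
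$$\ell_a(\nu(u)\tau(a)v)=P_a(u).$$
The relation $T_yf=0$ says that
$$P_a(u)=-\sum_{b\in\F_y}P_{at_y}(u+a_y^2bt_y)$$
on $\A$. By uniqueness this is an identity of polynomials. Since also $T_yv=0$, the form $\ell_{at_y}$ extends $\ell_a$. By Lemma \ref{fs}(b), the $\ell_a$ define a linear form $\ell$ on all of ${\bf V}^S$. By the Iwasawa decomposition, $\ell(gv)=f(g)$ for $g\in G(\A^S)$, and this property characterizes $\ell$.

The $P_a$ are invariant under $\ov K$ and under $\Lambda_S\otimes k$, for an open subgroup $\Lambda_S\subset\A_S$ independent of $a$. So $\ell$ is fixed by $\nu(b)$ for all $b\in\ov K$ vanishing to sufficiently high order above $S$. The linear form attached to $w_0f$ is $w_0\ell$, so the same holds for $\nu^-(b)$. Hence $\ell\in\Theta_S$. As $G(K)G(\A^S)$ is dense, $f=f_\ell$.

Let $f\ne0$. Then $\ell$ is non-zero on some vector of weight $2n$ for the constant torus $\tau(k^\times)$. The vector $\tau(a)v$ has weight $-2(p-1)\deg a$. So some $P_a$ has a non-zero homogeneous component of degree $n+(p-1)\deg a$, and Lemma \ref{lift} gives $\exc(f)\ge n$. Similarly $\exc(w_0f)\ge-n$.\epf

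\begin{satz}\label{struc}
(a) Every irreducible $G(F_x)$-subquotient of $\cA^t$ is isomorphic with some $V(\bl)$.

(b) A non-zero $f\in\cA^t$ has $\wid(f)\ge0$. If $\wid(f)=0$, then $f$ is a theta function of level $p-1$.
\end{satz}

\pf (a) Write the subquotient as $L/L'$, with $L$ generated by one form. Choose $S\supset S_0$ such that $L$ is fixed by $G({\mathcal O}_y)$ for all $y\notin S$. By an operator $R$ of length $n$ we mean a product of elements of $n$ spaces $\cN_y$, at distinct places outside $S$. By an operator $Q$ of length $n'$ we mean a product of $n'$ operators $Q_{\eta,X}$.

For $0\ne f\in L$ let $n$ be the maximal length of an $R$ with $Rf\ne0$. It is finite by Lemma \ref{nil1}. Each $R$ of length $n$ maps the $G(F_x)$-span $\langle f\rangle$ into $\cA_0^t$.

Let $n'$ be the maximal length of a $Q$ with $QRf\ne0$ for some such $R$. This is finite as well. Indeed, by Lemma \ref{rel}, every translate of $Rf$ under $\nu(\prod{\mathcal O}_y){\mathcal C}$ is a sum of forms in $\cA^t_0$ whose widths are bounded independently of $R$. The proof of Lemma \ref{nil2} applies to each summand.

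Now choose $f\in L-L'$ with $(n,n')$ lexicographically minimal. The operators $QR$ of lengths $(n',n)$ commute with $G(F_x)$. By minimality, their common kernel on $\langle f\rangle$ lies in $L'$. By maximality, their images are killed by all $Q_{\eta,X}$, hence by ${\bf J}$. So Proposition \ref{alg} shows that $L/L'$ is a quotient of a smooth subrepresentation of a product of spaces $\Theta_{S'}$.

By Proposition \ref{thint}, each factor has the form $\bigoplus_\bl V(\bl)\otimes E_\bl$ for vector spaces $E_\bl$. There are finitely many $V(\bl)$, and they are admissible. Hence the smooth part of the product has the same form, and (a) follows.

(b) Apply to $f$ elements (\ref{gen1}), (\ref{gen2}) at distinct unramified places, for as long as this is possible with a non-zero result. Then apply operators $Q_{\eta,c\se}$ in the same way. By Lemmas \ref{nil1} and \ref{nil2} this stops, with some $0\ne f'\in\cA^t_0$.

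By (\ref{equi}), $f'$ is killed by $Q_{\eta,c\Ad(g)\se}$ for all $g$ in an open subgroup of $G(F_\infty)$. The elements $\Ad(g)\se$ span ${\mathfrak g}\otimes k((t))$, so ${\bf J}f'=0$. By Proposition \ref{alg}, $f'$ is a theta function and $\wid(f')\ge0$. Each step lowered the width. Thus $\wid(f)\ge0$, and equality forces $f=f'$.\epf

\section{The case of unit-root cusp forms}\label{cusp}

\noindent{\bf Definition:} A cuspidal automorphic representation $\Pi$ of $\GL_2(\A)$ over $\ov\Q_p$ is {\it unit-root} if its central character has values in $\ov\Z_p^\times$ and its Satake parameters, in the unitary normalization, lie in $\ov\Z_p^\times$ at almost all places.\medskip

We use the theory of Whittaker models and $L$-functions from \cite{jl}. Fix a non-trivial character $\psi$ of $\A/K$. A form $f\in\Pi$ has the expansion
$$f(\nu(u)\,{\rm diag}(a,1))=\sum_{s\in K^\times}W_f(sa)\psi(su),$$
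a finite sum, where $W_f$ is its Kirillov function on $\A^\times$. If $f$ is spherical everywhere, its {\it first Fourier coefficient} is $W_f(a_0)$, where $a_0\prod{\mathcal O}_y$ is the largest $\prod{\mathcal O}_y$-lattice on which $\psi$ is trivial.

\begin{lem}\label{whit}
Let $\Pi$ be unit-root and $f\in\Pi$.

(a) The Satake parameters of $\Pi$ are integral at all unramified places. There is a constant $c$ with $\val\,W_f(a)\ge-\frac12\deg a-c$ for all $a$.

(b) If $f$ is $\ov\Z_p$-valued with reduction $\ov f$, then $\exc(\ov f|_{G(\A)})\le(p-1)c$. In particular $\ov f|_{G(\A)}$ is tempered.
\end{lem}

\pf (a) Let $\chi$ be a Hecke character of finite order. In the variable $Z=p^{-s}$, the function $L(\Pi\otimes\chi)$ and the inverse local factors are polynomials with constant term $1$. For large $S$, the polynomial
$$L(\Pi\otimes\chi)\prod_{y\in S}L(\Pi_y\otimes\chi_y)^{-1}$$
has integral coefficients, by its Euler product. So the inverse roots of all its factors are integral. Hence $L(\Pi_y\otimes\chi_y)\in\ov\Z_p[[Z]]$ for every $y$.

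For a local Kirillov function $W_y$, the series
$$\sum_np^{nd_y/2}Z^{nd_y}\int_{{\mathcal O}_y^\times}(W_y\chi_y)(t_y^nb)\,db$$
is $L(\Pi_y\otimes\chi_y)$ times a Laurent polynomial, so its coefficients are bounded. Every character of ${\mathcal O}_y^\times$ comes from some $\chi$, and only finitely many of them contribute to $W_y$. This gives the required bound at $y$. For almost all $y$ it holds with constant $0$, and we take the product.

(b) The Fourier coefficients of $u\mapsto f(\nu(u)\tau(a))$ have valuation at least $-\deg a-c$. Taking a difference multiplies each of them by some $\zeta-1$ with $\zeta^p=1$, which has valuation at least $1/(p-1)$. So the $n$-fold differences have zero reduction as soon as $n>(p-1)(\deg a+c)$. The same reasoning applies to all translates of $f$.\epf

\begin{satz}\label{main}
Let $x$ be any place of $K$.

(a) If $\Pi$ is unit-root, every irreducible $\GL_2(F_x)$-subquotient of $\ov\Pi$ is isomorphic with $\pi(M)$ for a simple supersingular Hecke module $M$.

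(b) Every $\pi(M)$ occurs in this way, with $\Pi$ attached to a Galois representation of finite image.
\end{satz}

\pf (a) Such a subquotient $\pi$ has a central character, and $F_x^\times G(F_x)$ is normal of finite index. So $\pi$ contains an irreducible $G(F_x)$-representation $\pi_0$. It is a subquotient of the $G(F_x)$-span $L$ of a single element of $\ov\Pi$.

Let $U\subset\GL_2(\A^x)$ be a compact open subgroup fixing $L$. As $p$ is odd, $K^\times(\A^\times)^2\det(U)$ is open of finite index in $\A^\times$. Choose $g_1,\ldots,g_m\in\GL_2(\A^x)$ whose determinants represent its cosets. By Lemma \ref{whit}, the map $\ov f\mapsto((g_i\ov f)|_{G(\A)})_i$ is a $G(F_x)$-equivariant embedding $L\to(\cA^t)^m$. Theorem \ref{struc}(a) gives $\pi_0\cong V(\bl)$, and hence $\pi\cong\pi(M)$.

(b) A simple supersingular module $M$ is determined by its central character together with any one of the characters of $\ov T$ occurring in it \cite{vig}. Choose tame characters $\chi_1,\chi_2$ of $F_x^\times$, of finite order, such that $\chi_1\chi_2$ and $(\chi_1\otimes\chi_2)|_{\ov T}$ lift these data.

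Take a quadratic extension of $K$ which splits at $x$. By the Grunwald--Wang theorem, it has a Hecke character of finite order with components $\chi_1,\chi_2$ above $x$ and with distinct components above some other split place. The induced Galois representation is irreducible of finite image. Its automorphic representation $\Pi$ is unit-root, and $\Pi_x$ is the principal series of $\chi_1\otimes\chi_2$.

Choose an $I_0$-fixed form in $\Pi$ on which $\ov T$ acts by $\chi_1\otimes\chi_2$. Cusp forms have compact support modulo $\GL_2(K)$ and the centre, so we can scale it to be integral with non-zero reduction. The $\GL_2(F_x)$-representation generated by this reduction has an irreducible quotient. By (a) that quotient is some $\pi(M')$, and comparing characters gives $M'\cong M$.\epf

\begin{satz}\label{drin}
Let $K$ have genus $g$ and constant field $\F_{q_0}$. Let $\Pi$ be unit-root and everywhere unramified, and let $f\in\Pi$ be the spherical vector with first Fourier coefficient $q_0^{g-1}$. Then $f$ has values in $\ov\Z_p$. For each $b\in\A^\times$, the function $h\mapsto\ov f(h\,{\rm diag}(b,1))$ on $G(\A)$ is a theta function of level $p-1$.
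\end{satz}

\pf We have $\val(q_0^{g-1})=-\frac12\deg a_0$. By Lemma \ref{whit}(a) and the formula for the unramified Whittaker functions, $\val\,W_f(a)\ge-\frac12\deg a$ for all $a$.

Let $\xi\in\ov\Z_p$ be non-zero and such that $\xi f$ is integral. Let $f^{(b)}\in\cA^t$ be the reduction of $h\mapsto\xi f(h\,{\rm diag}(b,1))$. Lemma \ref{whit}(b) gives
$$\exc(f^{(b)})\le(p-1)\big(\tfrac12\deg b-\val\,\xi\big).$$
Now $w_0f^{(b)}$ is a scalar multiple of $f^{(1/b)}$. Hence
$$\wid(f^{(b)})\le-2(p-1)\,\val\,\xi.$$
If $f$ were not integral, we could choose $\xi$ with $\val\,\xi>0$ and some $f^{(b)}\ne0$. This contradicts Theorem \ref{struc}(b). So we may take $\xi=1$. Then $\wid(f^{(b)})\le0$, and Theorem \ref{struc}(b) shows that $f^{(b)}$ is a theta function.\epf

\begin{thebibliography}{99}
\bibitem{abe}{\it T. Abe}, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, J. Amer. Math. Soc. {\bf 31} (2018).
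\bibitem{bre}{\it C. Breuil}, Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$ I, Compositio Math. {\bf 138} (2003).
\bibitem{loc}{\it C. Breuil, F. Herzig, Y. Hu, K. Kozio\l, S. Morra, B. Schraen, S. W. Shin}, To be or not to be local, arXiv:2606.28818.
\bibitem{bp}{\it C. Breuil, V. Pa\v sk\=unas}, Towards a modulo $p$ Langlands correspondence for $\GL_2$, Mem. Amer. Math. Soc. {\bf 216} (2012).
\bibitem{col}{\it P. Colmez}, Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules, Ast\'erisque {\bf 330} (2010).
\bibitem{dkk}{\it C. De Concini, V. Kac, D. Kazhdan}, Boson-fermion correspondence over $\Z$, in: Infinite-dimensional Lie algebras and groups, World Scientific, 1989.
\bibitem{eme}{\it M. Emerton}, Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$, preprint, 2011.
\bibitem{fal}{\it G. Faltings}, Algebraic loop groups and moduli spaces of bundles, J. Eur. Math. Soc. {\bf 5} (2003).
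\bibitem{fs}{\it B. Feigin, A. Stoyanovsky}, Functional models for representations of current algebras and semi-infinite Schubert cells, Funct. Anal. Appl. {\bf 28} (1994).
\bibitem{gar}{\it H. Garland}, The arithmetic theory of loop algebras, J. Algebra {\bf 53} (1978); The arithmetic theory of loop groups, Publ. Math. IHES {\bf 52} (1980).
\bibitem{gls}{\it E. Ghate, D. Le, M. Sheth}, Non-admissible irreducible representations of $p$-adic $\GL_n$ in characteristic $p$, Represent. Theory {\bf 27} (2023).
\bibitem{gk}{\it E. Grosse-Kl\"onne}, From pro-$p$ Iwahori-Hecke modules to $(\varphi,\Gamma)$-modules I, Duke Math. J. {\bf 165} (2016).
\bibitem{gk2}{\it E. Grosse-Kl\"onne}, Supersingular Hecke modules as Galois representations, Algebra Number Theory {\bf 14} (2020).
\bibitem{hu}{\it Y. Hu}, Diagrammes canoniques et repr\'esentations modulo $p$ de $\GL_2(F)$, J. Inst. Math. Jussieu {\bf 11} (2012).
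\bibitem{jl}{\it H. Jacquet, R. P. Langlands}, Automorphic forms on $\GL(2)$, Lecture Notes in Math. {\bf 114}, Springer, 1970.
\bibitem{kk}{\it C. Kaiser, K. K\"ohler}, A fixed point formula of Lefschetz type in Arakelov geometry III, Invent. Math. {\bf 147} (2002).
\bibitem{koz}{\it K. Kozio\l}, Non-equivalence of pro-$p$-Iwahori invariants, arXiv:2608.19570.
\bibitem{kum}{\it S. Kumar}, Kac-Moody groups, their flag varieties and representation theory, Progr. Math. {\bf 204}, Birkh\"auser, 2002.
\bibitem{lai}{\it C.-J. Lai}, On Weyl modules over affine Lie algebras in prime characteristic, arXiv:1310.3696.
\bibitem{mat}{\it O. Mathieu}, Formules de caract\`eres pour les alg\`ebres de Kac-Moody g\'en\'erales, Ast\'erisque {\bf 159--160} (1988).
\bibitem{oll}{\it R. Ollivier}, Le foncteur des invariants sous l'action du pro-$p$-Iwahori de $\GL_2(F)$, J. Reine Angew. Math. {\bf 635} (2009).
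\bibitem{pri}{\it M. Primc}, Vertex operator construction of standard modules for $A_n^{(1)}$, Pacific J. Math. {\bf 162} (1994).
\bibitem{ray}{\it M. Raynaud}, Sch\'emas en groupes de type $(p,\ldots,p)$, Bull. Soc. Math. France {\bf 102} (1974).
\bibitem{she}{\it M. Sheth}, On irreducible supersingular representations of $\GL_2(F)$, arXiv:2210.07283.
\bibitem{tsu}{\it N. Tsuzuki}, Finite local monodromy of overconvergent unit-root $F$-isocrystals on a curve, Amer. J. Math. {\bf 120} (1998).
\bibitem{vig}{\it M.-F. Vign\'eras}, Representations modulo $p$ of the $p$-adic group $\GL(2,F)$, Compositio Math. {\bf 140} (2004).
\end{thebibliography}
\end{document}
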